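\documentclass[11pt]{amsart}
\usepackage[margin=1.35in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand\sO{{\mathcal O}}
\newcommand\sL{{\mathcal L}}
\newcommand\sM{{\mathcal M}}
\newcommand\sQ{{\mathcal Q}}
\newcommand\sT{{\mathcal T}}
\newcommand\sV{{\mathcal V}}
\newcommand\Mb{\overline{\mathcal M}}
\newcommand\Yb{\overline{Y}}

\title[Split tangent sequences in the moduli space of curves]
{Split tangent sequences and totally geodesic subvarieties of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an algebraic surface in $\sM_{g,n}$ is totally geodesic for the
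Teichm\"uller metric if and only if its logarithmic tangent sequence splits.
We also show that the tangent sequence of a complete subvariety of positive
dimension never splits. These are analogues for $\sM_{g,n}$ of theorems of
Van de Ven, Mok, and M\"oller--Viehweg.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a closed irreducible subvariety of positive dimension of the moduli
space $\sM=\sM_{g,n}$ of smooth pointed complex curves. We regard $\sM$ and its
Deligne--Mumford compactification $\Mb=\sM\cup\Delta$ as orbifolds, and local
statements refer to orbifold charts. Let $\phi\colon\Yb\to\Mb$ be the
normalization of the closure of $N$, and set $D=\phi^{-1}(\Delta)_{\rm red}$ and
$Y=\Yb\smallsetminus D$. If $f$ is the family of stable curves over $\Yb$ and
$\Sigma$ is the divisor of marked points, then the dual of the Kodaira--Spencer
map is a morphism
\begin{equation}\label{eq:ks}
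\kappa\colon\ \sQ\,:=\,f_*\big(\omega_f^{\otimes 2}(\Sigma)\big)
\,\simeq\,\phi^*\Omega^1_{\Mb}(\log\Delta)\;\longrightarrow\;\Omega^1_{\Yb}(\log D)
\end{equation}
to the reflexive sheaf of logarithmic forms. The subvariety $N$ is
\emph{totally geodesic} if it contains every Teichm\"uller disc tangent to it at
a smooth point. Totally geodesic curves are called Teichm\"uller curves. Totally
geodesic surfaces that do not come from covering constructions were discovered
in \cite{MMW} and \cite{EMMW}.

In several classical geometries the totally geodesic subvarieties can be
recognized without any reference to a metric. Van de Ven \cite{VdV} proved that a
submanifold of projective space whose tangent sequence splits is linear. Mok
\cite{Mok} proved the corresponding statement for compact submanifolds of ball
quotients (see \cite{MN} for higher rank), and M\"oller and Viehweg \cite{MV}
characterized the Kobayashi geodesic curves in $\mathcal A_g$ by the splitting of
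the logarithmic tangent sequence. We study the same problem in $\sM$.

\begin{defn}
The subvariety $N$ is \emph{splitting} if there is a morphism
$\sigma\colon\Omega^1_{\Yb}(\log D)\to\sQ$ with $\kappa\circ\sigma={\rm id}$.
\end{defn}

\begin{theorem}\label{thm:main}
Let $N\subset\sM_{g,n}$ be a closed irreducible subvariety of positive dimension.
\begin{enumerate}
\item If $\dim N\leq 2$, then $N$ is splitting if and only if it is totally geodesic.
\item If $N$ is complete, of any dimension, then $N$ is not splitting.
\end{enumerate}
\end{theorem}

For curves in $\sM_g$ this follows from the characterization of Teichm\"uller
curves by an Arakelov equality. That characterization is due to M\"oller
\cite{Mo} for $f_*\omega_f$, to Hu and Zuo for $f_*\omega_f^{\otimes2}$ (see
\cite[\S1]{HLZ}), and to Hu, L\"u and Zuo \cite{HLZ} for all powers. We know of
no earlier result of this kind for $\dim N\geq 2$. We do not settle the case of
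non-complete subvarieties of dimension at least three. For these we show that
totally geodesic implies splitting, but we obtain the converse only under the
additional hypothesis of Theorem \ref{thm:max}.

The proof compares two norms on the cotangent bundle $T^*Y$. Over $Y$ the bundle
$\sQ$ carries its Narasimhan--Simha norm $\|q\|=\int|q|$. This induces a quotient
norm $\|\xi\|=\min\{\|q\|\mid\kappa q=\xi\}$, while a splitting gives the norm
$\|\sigma\xi\|$. We set
\[
\rho(\xi)\,:=\,\log\|\sigma\xi\|-\log\|\xi\|\,\geq\,0 .
\]
Through every nonzero $\xi$ there is a holomorphic disc along which $\rho$ has
nonnegative Laplacian at $\xi$, and the Laplacian is positive if $\rho(\xi)>0$.
To apply the maximum principle on a non-compact $Y$ we perturb $\rho$ by a
function that we call a \emph{barrier} (Definition \ref{def:barrier}). On a
compact $Y$ the zero function is a barrier.

\begin{theorem}\label{thm:max}
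Let $\phi\colon Y\to\sM$ be a proper holomorphic immersion of a connected complex
orbifold of positive dimension, and let $\sigma$ be a holomorphic right inverse
of $\kappa\colon\phi^*T^*\sM\to T^*Y$. If $\sigma$ admits a barrier, then
$\rho=0$ and $\phi(Y)$ is totally geodesic.
\end{theorem}

\begin{theorem}\label{thm:barrier}
If $\dim N\leq 2$, then every splitting of \eqref{eq:ks} admits a barrier over $Y$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $N$ is splitting, then $Y$ is smooth and $\phi|_Y$ is an immersion by Lemma
\ref{lem:smooth}. Theorems \ref{thm:max} and \ref{thm:barrier} therefore give one
implication in (1), and Proposition \ref{prop:converse} gives the other. Part (2)
follows from Theorem \ref{thm:max} because Teichm\"uller discs are unbounded in
$\sM$ (see Corollary \ref{cor:compact}).
\end{proof}

In \S\ref{sec:applications} we give consequences for compact families of curves,
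and a numerical criterion for a surface to be totally geodesic.

\section{The curvature of the $L^1$-norm}\label{sec:norm}

The computations of this section are variants of those made by Royden \cite{Ro}
in his study of the Teichm\"uller metric. We give the proofs because the norms
are not smooth. For background we refer to \cite{Ga}.

Let $X$ be a point of the Teichm\"uller space $\sT$. The cotangent space at $X$
is the space $Q(X)$ of integrable holomorphic quadratic differentials on the
punctured curve. The tangent space is the quotient of the space $L^\infty$ of
Beltrami differentials by the annihilator of $Q(X)$. We write $[\nu]$ for the
class of $\nu$, and $\|v\|$ for the Teichm\"uller norm, which is dual to the
$L^1$-norm.

The Beltrami equation defines a holomorphic submersion $\Phi$ from the unit ball
of $L^\infty$ to $\sT$. Let $F$ be the quasiconformal map with coefficient $\mu$,
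and let $p$ be a covector at $\Phi(\mu)$. The pullback of $p$ under $d\Phi_\mu$
is integration against $\widehat p:=(p\circ F)F_z^2\in L^1(X)$, and a change of
variables gives
\begin{equation}\label{eq:norm}
\|p\|\,=\,\int_X|\widehat p\,|\,\big(1-|\mu|^2\big).
\end{equation}
Since $\Phi$ is holomorphic, $\widehat p\in L^1(X)$ depends holomorphically on
$(\mu,p)$. If a subspace $W\subset L^\infty$ maps isomorphically onto $T_X\sT$,
then $\Phi|_W$ is a chart centered at $X$. We can choose $W$ to contain any given
$\nu$ with $[\nu]\neq0$.

For a real function $h$, continuous near $0\in\mathbb C$, we set
\[
\sL h\,:=\,\liminf_{r\to0}\frac1{r^2}
\Big(\frac1{2\pi}\int_0^{2\pi}h(re^{i\theta})\,d\theta-h(0)\Big).
\]
The operator $\sL$ is superadditive, and it equals
$\partial_s\partial_{\bar s}h(0)$ if $h$ is smooth. If $h_1\geq h_2$ with equality
at $0$, then $\sL h_1\geq\sL h_2$. For nonzero $p\in Q(X)$ and $v\in T_X\sT$ we
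define
\[
\Theta(p,v)\,:=\,\frac1{\|p\|}\,\inf_{[\nu]=v}\int_X|\nu|^2|p| .
\]

\begin{prop}\label{prop:curv}
The function $\Theta$ is upper semicontinuous and has the following properties.
\begin{enumerate}
\item If $p(s)$ is a holomorphic disc in $T^*\sT$ with $p(0)=p\ne0$ whose
projection to $\sT$ has derivative $v\neq0$ at $0$, then
$\sL\log\|p(s)\|\geq-\Theta(p,v)$.
\item If $v=[\bar q/|q|]$ with $0\ne q\in Q(X)$, then $\Theta(p,v)\leq1$, and the
inequality is strict unless $p\in\mathbb Cq$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a representative $\nu$ of $v$ and a chart $W\ni\nu$. A vector $v'$ near $v$
is of the form $d\Phi_\mu(\nu')$ with $(\mu,\nu')\in W\times W$ near $(0,\nu)$.
It has a representative of modulus $|\nu'|/(1-|\mu|^2)$ on $\Phi(\mu)$, so
\[
\Theta(p',v')\,\leq\,\frac1{\|p'\|}\int_X\frac{|\nu'|^2}{1-|\mu|^2}\,|\widehat{p'}| .
\]
The right-hand side is continuous, and semicontinuity follows.

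In (1) the projected disc is $\mu(s)=s\nu+O(s^2)$ in the chart $W$. By
\eqref{eq:norm},
\[
\log\|p(s)\|\,=\,\log\|\widehat p(s)\|_{L^1}-\frac{|s|^2}{\|p\|}\int_X|\nu|^2|p|+O(|s|^3).
\]
The first term is subharmonic, being the logarithm of the norm of a holomorphic
map to a Banach space. As $\nu$ is arbitrary, this proves (1).

The inequality in (2) is clear. If equality holds, then $\bar q/|q|$ realizes the
infimum. Taking the first variation shows that $q|p|/|q|$ is killed by the
annihilator of the finite-dimensional space $Q(X)$, and so belongs to $Q(X)$.
Thus $|p/q|$ agrees almost everywhere with a meromorphic function. That function
is real-valued, hence constant, and then $p/q$ is constant too.
\end{proof}

For the rest of this section $\phi\colon Y\to\sM$ and $\sigma$ are as in Theorem
\ref{thm:max}, but no barrier is assumed. Locally we regard $Y$ as a submanifold
of $\sT$. The quotient norm on $T^*Y$ is dual to the Teichm\"uller norm on $TY$.
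Every $\xi$ has a unique lift $q$ with $\|q\|=\|\xi\|$, which we call its
\emph{minimal lift}. Indeed, the ratio of two such lifts is positive almost
everywhere by the equality case of the triangle inequality, hence constant, hence
equal to one.

\begin{defn}\label{def:test}
A \emph{test disc} through $\xi\neq0$ is a germ of a holomorphic disc $\xi(s)$ in
$T^*Y$ with $\xi(0)=\xi$ such that
\[
\|v\|=1,\qquad \xi(v)=\|\xi\|,\qquad \sL\big(-\log\|\xi(s)\|\big)\geq1 .
\]
Here $v\in TY$ is the derivative at $0$ of the projection of the disc to $Y$.
\end{defn}

The first two conditions force $v=[\bar q/|q|]$, where $q$ is the minimal lift of
$\xi$. To see this, represent $v$ by some $\nu$ with $\|\nu\|_\infty=1$, using the
Hahn--Banach theorem. Then $\int\nu q=\int|q|$, and so $\nu=\bar q/|q|$.

\begin{prop}\label{prop:test}
There is a test disc through every nonzero $\xi\in T^*Y$. Along any test disc we
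have $\sL\rho\geq1-\Theta(\sigma\xi,v)$, and the right-hand side is positive if
$\rho(\xi)>0$.
\end{prop}

\begin{proof}
Choose a unit vector $v\in TY$ with $\xi(v)=\|\xi\|$. Let $q$ be the minimal lift
of $\xi$, put $\nu=\bar q/|q|$, and choose a chart $W\ni\nu$. Let $p$ be the
one-form with constant coefficients on $W$ given by integration against $q$. In a
coordinate where $q=dz^2$, the quasiconformal map with coefficient $s\nu$ is
$z\mapsto z+s\bar z$. Hence the terminal differential $q_s=d(z+s\bar z)^2$ on
$\Phi(s\nu)$ satisfies $\widehat q_s=q$. It follows that $p=q_s$ along the
Teichm\"uller disc $s\mapsto\Phi(s\nu)$.

Let $\gamma$ be a disc in $Y$ with $\gamma'(0)=v$. In the chart it is given by
$\mu(s)=s\nu+O(s^2)$, so that $\widehat p(\gamma(s))=q+s^2h+O(s^3)$ for some
$h\in L^1(X)$. Since $q\neq0$ almost everywhere, dominated convergence gives
$\|q+\zeta h\|_{L^1}=\|q\|+{\rm Re}\big(\zeta\int\nu h\big)+o(|\zeta|)$.
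Together with \eqref{eq:norm} this yields
\begin{equation}\label{eq:expansion}
\|p(\gamma(s))\|\,=\,\|q\|\,(1-|s|^2)+{\rm Re}(cs^2)+o(|s|^2)
\end{equation}
for a constant $c$. Set $\xi(s)=\kappa\big(p(\gamma(s))\big)$. Then
$\|\xi(s)\|\leq\|p(\gamma(s))\|$ with equality at $0$, so $\xi(s)$ is a test disc.

The inequality for $\sL\rho$ follows from Proposition \ref{prop:curv}(1) applied
to $\sigma\xi(s)$. If $\Theta(\sigma\xi,v)=1$, then $\sigma\xi$ is a multiple of
$q$. As both are lifts of $\xi$, they are equal, and $\rho(\xi)=0$.
\end{proof}

\begin{prop}\label{prop:isometric}
If $\rho=0$, then $\phi(Y)$ is totally geodesic.
\end{prop}

\begin{proof}
The image $V$ of $\sigma$ is locally a complex submanifold of $T^*\sT$, and by
assumption it consists of the minimal lifts. We keep the notation of the previous
proof, and we claim that the curve $s\mapsto q_s$ is tangent to $V$ at $q$.

The disc $b(s)=\sigma\xi(s)$ lies in $V$, and $b(s)-p(\gamma(s))=sk+O(s^2)$ for
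some $k\in Q(X)$. Since $p(\gamma(s))$ and $q_s$ agree to first order, it is
enough to prove that $k=0$. We have $\widehat b(s)=q+sk+O(s^2)$ and
$\|b(s)\|\leq\|p(\gamma(s))\|$. By \eqref{eq:norm} and \eqref{eq:expansion}, the
mean of $\|\widehat b(s)\|_{L^1}$ over $|s|=r$ is at most $\|q\|+o(r^2)$. On the
other hand, Carleman's inequality says that the mean of $|\sum a_js^j|$ over
$|s|=r$ is at least $\big(\sum|a_j|^2r^{2j}/(j+1)\big)^{1/2}$. Applying it at
almost every point of $X$, we get
\[
\int_X\Big(\sqrt{|q|^2+r^2|k|^2/2}-|q|\Big)\,=\,o(r^2).
\]
Fatou's lemma now gives $\int|k|^2/|q|=0$, which proves the claim.

The strata of quadratic differentials are locally closed complex submanifolds of
$T^*\sT$, and on each of them the Teichm\"uller flow
$g_tq=\cosh^2(t)\,q_{\tanh t}$ is smooth \cite{Ve}. A dense open subset
$V^\circ\subset V$ lies in a single stratum. By the claim, the generator of the
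flow is tangent to $V^\circ$, so $g_tq\in V^\circ$ for $q\in V^\circ$ and small
$t$. The Teichm\"uller disc of $q$ therefore has a real arc in the closed analytic
set $\phi(Y)$, and hence lies in $\phi(Y)$. By continuity the same holds for every
nonzero $q\in V$. Finally, every unit vector $v\in TY$ satisfies $\xi(v)=\|\xi\|$
for some $\xi\neq0$, and so equals $[\bar q/|q|]$ for some $q\in V$.
\end{proof}

We will also need the behavior of the norm at the boundary \cite{Ma1}, \cite{LSY}.
Let $(t_i,y_j)$ be local coordinates on $\Mb$ in which $\Delta=\{\prod t_i=0\}$.
Near the origin,
\begin{equation}\label{eq:masur}
\Big\|\sum a_i\frac{dt_i}{t_i}+\sum b_j\,dy_j\Big\|\;\asymp\;
\sum|a_i|\log\frac1{|t_i|}+\sum|b_j|,
\end{equation}
where $\asymp$ means that the ratio of the two sides lies between two positive
constants. In other words, the Teichm\"uller metric is equivalent to a metric of
Poincar\'e type.

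\section{Totally geodesic subvarieties}

\begin{defn}\label{def:barrier}
A \emph{barrier} for $\sigma$ is a continuous real function $u$ on the bundle of
lines in $T^*Y$ which is bounded above and satisfies the following conditions.
\begin{enumerate}
\item For every $\varepsilon>0$, the function $\rho+\varepsilon u$ tends to
$-\infty$ as the base point leaves the compact subsets of $Y$.
\item There are a constant $C$ and a compact set $K\subset Y$ such that
$\sL u\geq-C$ along every test disc, and $\sL u\geq0$ along every test disc
centered over $Y\smallsetminus K$.
\end{enumerate}
\end{defn}

Barriers play the role that the functions of Eskin and Masur \cite{EM} play for
the recurrence of Teichm\"uller discs.

\subsection{Proof of Theorem \ref{thm:max}}

Suppose that $\rho(\xi_0)>0$ for some $\xi_0$. By condition (1), the function
$\rho+\varepsilon u$ attains its maximum at some $\xi_\varepsilon$ of norm one.
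For small $\varepsilon$ we have
\[
\rho(\xi_\varepsilon)\,\geq\,\rho(\xi_0)+\varepsilon\big(u(\xi_0)-\sup u\big)
\,\geq\,\rho(\xi_0)/2 .
\]
Take a test disc through $\xi_\varepsilon$, with vector $v_\varepsilon$. Along it
$\sL(\rho+\varepsilon u)\leq0$, so Proposition \ref{prop:test} gives
\[
0\,<\,1-\Theta(\sigma\xi_\varepsilon,v_\varepsilon)\,\leq\,-\varepsilon\,\sL u
\,\leq\,\varepsilon C .
\]
In particular $\sL u<0$, and $\xi_\varepsilon$ lies over $K$. The pairs $(\xi,v)$
over $K$ with $\|\xi\|=\|v\|=\xi(v)=1$ and $\rho(\xi)\geq\rho(\xi_0)/2$ form a
compact set. On this set $1-\Theta(\sigma\xi,v)$ is positive and lower
semicontinuous, so it has a positive minimum. Letting $\varepsilon\to0$ gives a
contradiction. Hence $\rho=0$, and Proposition \ref{prop:isometric} applies. \qed

\subsection{Splitting subvarieties}

We return to the setting of \eqref{eq:ks}, with $d=\dim N$ arbitrary.

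\begin{lemma}\label{lem:smooth}
If $N$ is splitting, then $Y$ is smooth and $\phi|_Y$ is an immersion.
\end{lemma}

\begin{proof}
The reflexive cotangent sheaf of $Y$ is a direct summand of $\sQ$. Near a given
point it is therefore free, with a basis $dy_1,\dots,dy_d$ pulled back from
coordinates on $\sM$. The dual vector fields commute, and their flows define a
germ $(\mathbb C^d,0)\to Y$ which is a right inverse of $(y_1,\dots,y_d)$. As $Y$
is reduced and locally irreducible of dimension $d$, this germ is an isomorphism.
\end{proof}

The first step in the next proof is known (\emph{cf}.\ \cite{Wr} and \cite{BS}).

\begin{prop}\label{prop:converse}
A totally geodesic subvariety of any dimension is splitting.
\end{prop}

\begin{proof}
The nonzero quadratic differentials whose Teichm\"uller discs lie in $N$ form a
closed ${\rm GL}_2^+(\mathbb R)$-invariant set. By \cite{EMM} and \cite{Fi}, such
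a set meets every stratum in an algebraic subset. Over the smooth locus of $N$ it
consists of the $q$ with $[\bar q/|q|]\in TN$, that is, of the minimal lifts. The
minimal lift $\sigma$ is continuous because it is unique, and we have just seen
that its graph is constructible. Hence it is holomorphic. Being homogeneous of
degree one, it is linear on the fibers.

The projector $P=\sigma\kappa$ has norm one. By \eqref{eq:masur} its entries in a
local frame of $\sQ$ grow at most logarithmically, so $P$ extends to the normal
space $\Yb$. It remains to show that $\kappa$ is surjective at a general point
$x$ of every prime divisor $R\subset\Yb$. For then $P$ factors through $\kappa$
outside a set of codimension two, and $\sigma$ extends by reflexivity.

Since $\phi$ is finite, $\phi|_R$ is an immersion at $x$. If $R\subset D$, then
some $dt_i/t_i$ has nonzero residue along $R$, and surjectivity follows. Otherwise
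let $U$ be a small neighborhood of $x$, so that $U$ is the normalization of
$\phi(U)$ and $\phi$ is an embedding on $U\smallsetminus R$. The annihilator $T$
of $\ker P_x$ has dimension $d$ and is the limit of the tangent spaces to
$\phi(U\smallsetminus R)$. Let $v\in T$ be a vector not tangent to $\phi(R)$. By
continuity, the germ of the Teichm\"uller disc tangent to $v$ lies in $\phi(U)$.
It does not lie in $\phi(R)$, so it lifts to $U$. Thus $v$ is in the image of
$d\phi_x$. These vectors span $T$, so $\phi$ is an immersion at $x$.
\end{proof}

\section{Further applications}\label{sec:applications}

\begin{cor}\label{cor:compact}
Let $f\colon\mathcal X\to Y$ be a family of smooth $n$-pointed curves of genus
$g$, with $2g-2+n>0$, over a compact connected complex manifold or orbifold of
positive dimension. Then the Kodaira--Spencer map
$T_Y\to R^1f_*T_{\mathcal X/Y}(-\Sigma)$ has no holomorphic left inverse.
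\end{cor}

\begin{proof}
Otherwise the classifying map is an immersion and Theorem \ref{thm:max} applies
with $u=0$. Hence the compact set $\phi(Y)$ contains a Teichm\"uller disc. But the
flat metric of every nonzero quadratic differential contains a cylinder
\cite{Ma2}. Along a suitable ray in the disc the modulus of this cylinder tends to
infinity, so the ray leaves every compact subset of $\sM$.
\end{proof}

\begin{cor}\label{cor:numerical}
Suppose that $\dim N=2$ and let $H$ be an ample class on $\Yb$. Every subsheaf
$\sV\subset\sQ$ of rank two on which $\kappa$ is injective satisfies
\[
\big(c_1(\sV)\cdot H\big)\,\leq\,\big((K_{\Yb}+D)\cdot H\big).
\]
Equality holds for some $\sV$ if and only if $N$ is totally geodesic. In that case
the splitting of $\kappa$ is unique.
\end{cor}

\begin{proof}
The difference of the two sides is the degree of the zero divisor of
$\det(\kappa|_{\sV})$. It vanishes exactly when $\kappa$ maps $\sV^{**}\subset\sQ$
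isomorphically onto $\Omega^1_{\Yb}(\log D)$, so the first two assertions follow
from Theorem \ref{thm:main}. By Theorems \ref{thm:max} and \ref{thm:barrier},
every splitting is the minimal lift.
\end{proof}

\begin{rmk}
Wright \cite{Wr} proved that $\sM_{g,n}$ contains only finitely many totally
geodesic subvarieties of dimension at least two. It therefore contains only
finitely many splitting surfaces.
\end{rmk}

\section{Proof of Theorem \ref{thm:barrier}}

Since $\sigma\kappa$ is an endomorphism of $\sQ$ on all of $\Yb$, the estimate
\eqref{eq:masur} shows that near every point of $D$
\begin{equation}\label{eq:growth}
\rho\,\leq\,C+\log\sum_i\log\frac1{|t_i|}.
\end{equation}
If $\dim N=1$, take a smooth function on $Y$ equal to $\log|z|$ near each point of
$D$, where $z$ is a local coordinate. By \eqref{eq:growth} it is a barrier. From
now on $\dim N=2$ and $D\neq\emptyset$. We first describe the boundary.

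\begin{lemma}\label{lem:orbifold}
After adding orbifold structure at finitely many points of $D$, we may assume that
$\Yb$ is smooth and that $D$ has normal crossings.
\end{lemma}

\begin{proof}
The sheaf $\Omega^1_{\Yb}(\log D)$ is locally free and $\kappa$ is surjective.
Hence $K_{\Yb}+D$ is Cartier, and it is locally generated by the pullback of a
logarithmic two-form on $\Mb$. This generator has logarithmic poles on any log
resolution, so $(\Yb,D)$ is log canonical. At a point of its reduced boundary, a
log canonical surface pair is the quotient of a smooth normal crossing pair by a
finite group acting freely outside the point \cite[\S4.1]{KM}. The splitting
extends to these new charts by Hartogs' theorem.
\end{proof}

Let $E$ be the normalization of a component of $D$. We write $S\subset E$ for the
preimage of the double points of $D$, and $N_E$ for the normal bundle of the
immersion $E\to\Yb$.

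\begin{lemma}\label{lem:degrees}
We have $\deg\Omega^1_E(S)>0$ and $\deg N_E<0$.
\end{lemma}

\begin{proof}
Over $E\smallsetminus S$ the stable curves have constant topological type. After a
finite \'etale cover of $E\smallsetminus S$, their normalizations form families of
smooth pointed curves, where the branches of the nodes are marked. One of these
families is not isotrivial because $\phi$ is finite. Thus the universal cover of
$E\smallsetminus S$ has a nonconstant map to a Teichm\"uller space, which is a
bounded domain. This gives the first inequality.

For the second, pass to a finite cover of $E$ over which the branches of the nodes
are sections. Choose a node with branches $x$ and $x'$ such that $x$ lies on a
non-isotrivial component. The cotangent line class of a marked point is nef on the
moduli space of stable pointed curves, and it has positive degree on every
complete curve not contained in the boundary \cite[Theorem 0.4]{Ke}. Hence the
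product $T_x\otimes T_{x'}$ of the tangent lines has negative degree. This product
is the pullback of the normal bundle of the corresponding branch $\{t=0\}$ of
$\Delta$. If $t$ vanishes to order $k$ along $E$, then its leading term is a
nonzero morphism $N_E^{\otimes k}\to T_x\otimes T_{x'}$. Therefore $\deg N_E<0$.
\end{proof}

The next lemma uses the splitting along the boundary.

\begin{lemma}\label{lem:poincare}
The Teichm\"uller norm on $Y$ is of Poincar\'e type along $D$. That is, if
$D=\{z=0\}$, respectively $D=\{zw=0\}$, in local coordinates $(z,w)$, then
\[
\|a\,z\partial_z+b\,\partial_w\|\asymp\frac{|a|}{-\log|z|}+|b|,
\quad\text{respectively}\quad
\|a\,z\partial_z+b\,w\partial_w\|\asymp\frac{|a|}{-\log|z|}+\frac{|b|}{-\log|w|}.
\]
\end{lemma}

\begin{proof}
Let $x$ be the origin, and let $(t_i,y_j)$ be coordinates centered at $\phi(x)$.
Each $t_i$ pulls back to a monomial times a unit, so the upper bounds follow from
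the dual form of \eqref{eq:masur}.

Let $E$ correspond to the branch $\{z=0\}$. Let $\sQ_0\subset\sQ|_E$ be the kernel
of the residue maps along those branches of $\Delta$ that contain the image of
$E$. The quotient $\sQ|_E/\sQ_0$ becomes trivial on a finite cover of $E$. The
line subbundle $\Omega^1_E(S)\subset\Omega^1_{\Yb}(\log D)|_E$ has positive degree,
so $\sigma$ maps it into $\sQ_0$. Hence the image of $\sQ_0$ under $\kappa$
contains $\Omega^1_E(S)$ in every fiber. The fiber of $\sQ_0$ at $x$ is spanned by
the $dy_j$ and by those $dt_i/t_i$ for which $t_i$ is not identically zero on
$\{z=0\}$.

If $D=\{z=0\}$, there is no such $t_i$, so some $y_j$ restricts to a coordinate on
$D$. After a change of coordinates we have $y_j=w$ and $t_1=z^k$. If $D=\{zw=0\}$,
then every $\kappa(dy_j)$ vanishes at $x$ as a logarithmic form, so some $t_i$ is a
unit times a power of $w$. By symmetry another one is a unit times a power of $z$,
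and the two units can be absorbed into the coordinates. In both cases
\eqref{eq:masur} gives the lower bound.
\end{proof}

We now construct the barrier as a maximum of two kinds of functions. The first
kind measures the residue of $\xi$ along $D$, and gets its positivity from the
last condition in Definition \ref{def:test}. The second is used where that residue
is very small, and gets its positivity from $\deg N_E<0$.

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
\emph{Step 1. Charts.} All charts will be defined on a neighborhood of the closed
unit bidisc, with $D$ a union of coordinate axes and the orbifold group acting by
unitary monomial matrices. Choose disjoint charts $(z_1,z_2)$ at the double points,
and put $\ell_i=-\log|z_i|$. Let $\ell=-\log|s_D|$, where $s_D$ is the canonical
section of $\sO(D)$ and the smooth metric is chosen so that $\ell=\ell_1+\ell_2$ on
these bidiscs. Set $m=\min(\ell_1,\ell_2)$ on these bidiscs and $m=0$ elsewhere.
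Fix a smooth function $\chi$ on $[0,\infty)$ with $0\leq\chi(x)\leq x$, such that
$\chi(x)=0$ for $x\leq1$ and $\chi(x)=x$ for $x\geq2$. Then $\chi(m)$ is smooth in
a neighborhood of the smooth part $D^\circ$ of $D$.

Choose finitely many charts $U_\alpha$ with coordinates $(z,w)$, in which $\{z=0\}$
is a branch of $D$, such that the discs $\{z=0,\,|w|<1/2\}$ cover the normalization
of $D$. We include each chart at a double point twice, once for each ordering of
its coordinates, and we require the other charts to contain no double point. Set
$\chi_\alpha=\chi(-\log|w|)$ in the charts at double points, and
$\chi_\alpha=\chi(m)$ in the others. Let $e_\alpha=z\partial_z$.

\emph{Step 2. A function with a pole along $D$.} For $\delta>0$ set
$\varphi_0=-\ell+(1-\delta)\chi(m)$. The form
$\frac i\pi\partial\bar\partial\varphi_0$ extends smoothly across $D^\circ$, and
its restriction to $D^\circ$ vanishes near the double points. Its integral over
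$E$ is $-\deg N_E-\delta\deg S$. By Lemma \ref{lem:degrees} we can fix
$\delta\in(0,1)$ so that all these integrals are positive. There is then a smooth
function $h$ on the normalization of $D$ such that
$i\partial\bar\partial(\varphi_0+h)$ is positive on $D^\circ$. Extend
$h|_{D^\circ}$ to a bounded smooth function on the complement of the double points
in $\Yb$, and put $\varphi=\varphi_0+h$.

For a unit vector $v\in TY$ we write $\sL_v$ for the Levi form in the direction
$v$. By Lemma \ref{lem:poincare}, smooth forms on $\Yb$ are bounded on unit
vectors. In particular $\sL_v\ell$ is bounded, and
\begin{equation}\label{eq:loglog}
\sL_v(-\log\ell)\,=\,|\partial\ell(v)|^2/\ell^2+O(1/\ell).
\end{equation}
Near a compact subset of $D^\circ$, write $v=v_1z\partial_z+v_2\partial_w$, so that
$|v_1|/\ell+|v_2|\asymp1$. As $\ell\to\infty$ we have
$\sL_v\varphi\geq c|v_2|^2-o(1)$ for some $c>0$, and
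$\sL_v(-\log\ell)=|v_1|^2/4\ell^2+o(1)$. Hence for any $a>0$ and $L>0$ there is
$c>0$ such that
\begin{equation}\label{eq:strict}
\sL_v(a\varphi-\log\ell)\,\geq\,c
\qquad\text{where $m\leq L$ and $\ell$ is sufficiently large.}
\end{equation}

\emph{Step 3. Gluing.} The Levi forms of the functions $|w|^2+\chi_\alpha$ are
bounded on unit vectors near $D$. Fix $a\in(0,1/2)$ so that
$a\,\sL_v(|w|^2+\chi_\alpha)\leq1/2$ there. Consider the functions
\begin{align*}
T_\alpha(\xi)&=\log\frac{|\xi(e_\alpha)|}{\|\xi\|}-a|w|^2-a\chi_\alpha
&&\text{over the closed bidisc of }U_\alpha,\\
T_0&=C_0+a\varphi&&\text{over }\{m\leq L\}.
\end{align*}
Let $u_1$ be the maximum of those functions that are defined at a given point,
over the set $\{\ell>\ell_0\}$. We choose first $C_0$, then $L\geq2$, and then
$\ell_0$, each sufficiently large. The function $u_1$ is bounded above, because
$\|e_\alpha\|$ is bounded.

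In a chart at a double point, Lemma \ref{lem:poincare} shows that for each $\xi$
there is an ordering $\{i,j\}=\{1,2\}$ with
$|\xi(z_i\partial_{z_i})|\geq c\|\xi\|/(1+\ell_i)$. For this ordering,
\begin{equation}\label{eq:corner}
u_1(\xi)\,\geq\,-a\ell_j-\log(1+\ell_i)-C_1,
\end{equation}
where $C_1$ does not depend on $C_0$ or $L$. Using $T_0$ on $\{m\leq L\}$, we
obtain everywhere
\begin{equation}\label{eq:lower}
u_1\,\geq\,-a\ell-\log\ell-C,
\end{equation}
with $C$ independent of $\ell_0$. We claim that each of the functions $T_0$ and
$T_\alpha$ is strictly smaller than $u_1$ on the boundary of its domain. There are
three cases.

(a) \emph{The boundary $|z|=1$ for $T_\alpha$.} For large $\ell$ this occurs only
in a chart at a double point. There $m=0$ and $\chi_\alpha=\ell$, so that
$T_\alpha\leq C'-a\ell$ with $C'$ independent of $C_0$. On the other hand
$T_0=C_0-a\ell+ah$. Hence $T_\alpha<T_0$ if $C_0$ is large.

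(b) \emph{The boundary $m=L$ for $T_0$.} Say $\ell_2=L$ and $\ell_1=\ell-L$. Then
\[
T_0\,=\,C_0-a\ell_1-a\delta L+ah .
\]
If $i=2$ in \eqref{eq:corner}, then $u_1\geq-a\ell_1-\log(1+L)-C_1$, which exceeds
$T_0$ if $L$ is large. If $i=1$, then $u_1\geq-aL-\log(1+\ell_1)-C_1$, which
exceeds $T_0$ if $\ell_0$ is large.

(c) \emph{The boundary $|w|=1$ for $T_\alpha$.} For large $\ell$ the base point is
close to the circle $\{z=0,\,|w|=1\}\subset D^\circ$. It therefore lies in a chart
$U_\beta$ for the same branch of $D$ in which $|w_\beta|<1/2$, and
$\chi_\alpha=\chi_\beta=\chi(m)$ at this point. As logarithmic vector fields,
$e_\alpha$ and $e_\beta$ agree along the branch, so
\[
|\xi(e_\alpha-e_\beta)|\,\leq\,Ce^{-\ell}\|\xi\|.
\]
If $T_\alpha(\xi)=u_1(\xi)$, then \eqref{eq:lower} gives
$|\xi(e_\alpha)|\geq c\,\ell^{-1}e^{-a\ell}\|\xi\|$. As $a<1$, it follows that
$T_\beta(\xi)\geq T_\alpha(\xi)+3a/4-o(1)$. This is impossible if $\ell_0$ is
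large.

By the claim, $u_1$ is continuous, and at each point it agrees with one of the
functions $T_0$, $T_\alpha$ that is defined and at most $u_1$ in a neighborhood of
that point.

\emph{Step 4. Conclusion.} Take a test disc through a point where $u_1=T_\alpha$.
The function $\xi(s)(e_\alpha)$ is holomorphic and nonzero at $0$, so the logarithm
of its modulus is harmonic. Definition \ref{def:test} and the choice of $a$ give
$\sL T_\alpha\geq1/2$. At a point where $u_1=T_0$ we use \eqref{eq:strict} instead.
Together with \eqref{eq:loglog}, and after increasing $\ell_0$, this gives
\[
\sL(u_1-\log\ell)\,\geq\,c\,>\,0
\]
along every test disc centered over $\{\ell>\ell_0\}$. Since $\sL_v\ell$ is
bounded, there is $c'\in(0,1/2)$ such that $u_2=u_1-\log\ell-c'\ell$ satisfies
$\sL u_2\geq0$ along these discs.

Choose $C_2$ so that $C_2-\ell>u_2$ over $\{\ell_0<\ell\leq\ell_0+1\}$. Define
$u=\max(u_2,\,C_2-\ell)$ over $\{\ell>\ell_0\}$, and $u=C_2-\ell$ over the rest of
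$Y$. Then $u$ is continuous and bounded above, and $\sL u$ is uniformly bounded
below along test discs. By \eqref{eq:lower} and $a+c'<1$, we have $u=u_2$ outside a
compact subset of $Y$. This proves condition (2) of Definition \ref{def:barrier}.
Near $D$ we have $u\leq C-c'\ell$, while $\rho\leq C+\log\ell$ by
\eqref{eq:growth}. This proves condition (1), so $u$ is a barrier.
\end{proof}

\begin{thebibliography}{EMMW20}

\bibitem[BS24]{BS}
Frederik Benirschke and Carlos A. Serv\'an, \emph{Isometric embeddings of
Teichm\"uller spaces are covering constructions}, Adv. Math. \textbf{452} (2024).

\bibitem[EM01]{EM}
Alex Eskin and Howard Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic
Theory Dynam. Systems \textbf{21} (2001), 443--478.

\bibitem[EMM15]{EMM}
Alex Eskin, Maryam Mirzakhani, and Amir Mohammadi, \emph{Isolation,
equidistribution, and orbit closures for the ${\rm SL}(2,\mathbb R)$ action on
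moduli space}, Ann. of Math. (2) \textbf{182} (2015), 673--721.

\bibitem[EMMW20]{EMMW}
Alex Eskin, Curtis T. McMullen, Ronen E. Mukamel, and Alex Wright,
\emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc.
\textbf{33} (2020), 1039--1086.

\bibitem[Fil16]{Fi}
Simion Filip, \emph{Splitting mixed Hodge structures over affine invariant
manifolds}, Ann. of Math. (2) \textbf{183} (2016), 681--713.

\bibitem[Gar87]{Ga}
Frederick P. Gardiner, \emph{Teichm\"uller theory and quadratic differentials},
John Wiley \& Sons, New York, 1987.

\bibitem[HLZ26]{HLZ}
Tianzhi Hu, Xin L\"u, and Kang Zuo, \emph{Maximal destabilization of direct image
sheaves, Arakelov equality and Kobayashi geodesics}, arXiv:2611.39609 (2026).

\bibitem[Kee99]{Ke}
Se\'an Keel, \emph{Basepoint freeness for nef and big line bundles in positive
characteristic}, Ann. of Math. (2) \textbf{149} (1999), 253--286.

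\bibitem[KM98]{KM}
J\'anos Koll\'ar and Shigefumi Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge Tracts in Mathematics, vol.~134, Cambridge University Press,
Cambridge, 1998.

\bibitem[LSY04]{LSY}
Kefeng Liu, Xiaofeng Sun, and Shing-Tung Yau, \emph{Canonical metrics on the
moduli space of Riemann surfaces. I}, J. Differential Geom. \textbf{68} (2004),
571--637.

\bibitem[Mas76]{Ma1}
Howard Masur, \emph{The extension of the Weil--Petersson metric to the boundary of
Teichm\"uller space}, Duke Math. J. \textbf{43} (1976), 623--635.

\bibitem[Mas86]{Ma2}
Howard Masur, \emph{Closed trajectories for quadratic differentials with an
application to billiards}, Duke Math. J. \textbf{53} (1986), 307--314.

\bibitem[MMW17]{MMW}
Curtis T. McMullen, Ronen E. Mukamel, and Alex Wright, \emph{Cubic curves and
totally geodesic subvarieties of moduli space}, Ann. of Math. (2) \textbf{185}
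(2017), 957--990.

\bibitem[MN17]{MN}
Ngaiming Mok and Sui-Chung Ng, \emph{On compact splitting complex submanifolds of
quotients of bounded symmetric domains}, Sci. China Math. \textbf{60} (2017),
1057--1076.

\bibitem[Mok05]{Mok}
Ngaiming Mok, \emph{On holomorphic immersions into K\"ahler manifolds of constant
holomorphic sectional curvature}, Sci. China Ser. A \textbf{48} (2005), suppl.,
123--145.

\bibitem[M\"ol06]{Mo}
Martin M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve},
J. Amer. Math. Soc. \textbf{19} (2006), 327--344.

\bibitem[MV10]{MV}
Martin M\"oller and Eckart Viehweg, \emph{Kobayashi geodesics in $\mathcal A_g$},
J. Differential Geom. \textbf{86} (2010), 355--379.

\bibitem[Roy71]{Ro}
Halsey L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space},
Advances in the theory of Riemann surfaces, Ann. of Math. Studies, vol.~66,
Princeton University Press, Princeton, 1971, pp.~369--383.

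\bibitem[VdV59]{VdV}
Antonius Van de Ven, \emph{A property of algebraic varieties in complex projective
spaces}, Colloque G\'eom. Diff. Globale (Bruxelles, 1958), Centre Belge Rech.
Math., Louvain, 1959, pp.~151--152.

\bibitem[Vee90]{Ve}
William A. Veech, \emph{Moduli spaces of quadratic differentials}, J. Analyse
Math. \textbf{55} (1990), 117--171.

\bibitem[Wri20]{Wr}
Alex Wright, \emph{Totally geodesic submanifolds of Teichm\"uller space},
J. Differential Geom. \textbf{115} (2020), 565--575.

\end{thebibliography}

\end{document}
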